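# Voronoi summation and a converse theorem for reductive groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Hecke [He] proved in 1936 that a Fourier series is modular for $\mathrm{SL}(2,\mathbb Z)$ once the Dirichlet series with the same coefficients has the right analytic continuation and functional equation. Weil [We] and Jacquet–Langlands [JL] extended this to $\mathrm{GL}(2)$ in general, Jacquet, Piatetski-Shapiro and Shalika [JPSS] to $\mathrm{GL}(3)$, and Cogdell and Piatetski-Shapiro [CPS] to $\mathrm{GL}(n)$. All these converse theorems start from the Whittaker expansion, which cusp forms on other groups usually lack. Outside $\mathrm{GL}(n)$ there are results for special kinds of forms, among them forms on hyperbolic space [Ma], holomorphic Siegel forms [Im], and quaternionic forms on exceptional groups [Po].

Gourevitch, Gustafsson, Kleinschmidt, Persson and Sahi [GGKPS] showed that a cusp form on any reductive group is determined by its Fourier coefficients along the distinguished nilpotent orbits. The general converse problem is to decide which families of functions occur as these coefficients. We solve it for every connected reductive group over a number field, and for its finite covers, without restricting the local components. We know of no earlier converse theorem in this generality.

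The shape of the answer can be seen on $\mathrm{GL}(3)$. Let $\phi$ be a cusp form over a number field $k$, let $\psi$ be a nontrivial character of $k\backslash\mathbb A$, and put $u_{ij}(a)=1+aE_{ij}$. The nilpotent matrix $E_{31}$ gives the coefficient

$$\int_{k\backslash\mathbb A}\phi(u_{13}(z)g)\,\overline{\psi(z)}\,dz. \tag{1.1}$$

One can expand it along $u_{12}$ and then $u_{32}$, or along $u_{23}$ and then $u_{21}$. Let $W_b$ and $W'_b$ be the Whittaker coefficients of $\phi$ for the characters $\psi(n_{13}+bn_{32})$ and $\psi(n_{13}+bn_{21})$ of the two resulting maximal unipotent groups. Comparison of the expansions gives

$$\sum_{a\in k}\sum_{b\in k^*}W_b(u_{23}(a)g)=\sum_{a\in k}\sum_{b\in k^*}W'_b(u_{12}(a)g). \tag{1.2}$$

This is the adelic form of the identity on the Heisenberg group that underlies the Voronoi formula of Miller and Schmid, and their proof of the $\mathrm{GL}(3)$ converse theorem [MS]. The two sides correspond to the two directions in the torus $\operatorname{diag}(t,t^{-2},t)$, which centralizes $E_{31}$.

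Now let $G$ be any connected reductive group over $k$, and $\mathfrak g$ the Lie algebra of its derived group. An $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\mathfrak g$, possibly zero, defines a unipotent group $N_h=\exp\mathfrak g^h_{\ge2}$, a character $\psi_f$, and a Fourier coefficient

$$\phi_{h,f}(g)=\int_{N_h(k)\backslash N_h(\mathbb A)}\phi(ng)\,\overline{\psi_f(n)}\,dn. \tag{1.3}$$

The *rank* of $f$ is the $k$-rank of the centralizer of the triple in the derived group. Elements of rank zero are *distinguished*. Those of rank one are the distinguished elements of maximal proper Levi subalgebras. A *datum* is a family of functions $W_{h,f}$, for $f$ distinguished, with the elementary equivariance and growth properties of (1.3); see (2.10).

If $f$ has rank one, the split torus in its centralizer has two directions $\pm Y$. The recursion (4.4)–(4.5) attaches to them two functions $F^{\pm Y}_{h,f}$. These are built from the datum by finitely many sums over rational points and integrals over compact sets. In the example they are the two sides of (1.2). Write $a_t=\exp((\log t)Y)$ for $t>0$.

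**1.4 Theorem.** *For a datum $W$ on $G(\mathbb A)$, or on a finite central extension split over $G(k)$, the following are equivalent.*

a) *There is a cusp form $\phi$ with $\phi_{h,f}=W_{h,f}$ for all distinguished $f$.*

b) *For every $f$ of rank one, $W$ satisfies the Voronoi formula*

$$F^{Y}_{h,f}=F^{-Y}_{h,f}. \tag{1.5}$$

c) *For every $f$ of rank one and every $g$, the integrals*

$$I_\pm(s,g)=\int_0^\infty F^{\pm Y}_{h,f}(a_t^{\pm1}g)\,t^s\,\frac{dt}t\qquad(\operatorname{Re}s\gg0) \tag{1.6}$$

*continue to entire functions, bounded in vertical strips, and $I_+(s,g)=I_-(-s,g)$.*

*The conditions in* b) *and* c) *are read in order of decreasing orbit dimension: the series for $f$ are defined, and converge absolutely, once the conditions hold for the rank one orbits of larger dimension. The cusp form is unique.*

Here a cusp form is a smooth cuspidal function of uniform moderate growth. By uniqueness, a central character, an infinitesimal character, or Hecke eigenvalues pass from $W$ to $\phi$. Theorem 6.1 extends the equivalence of a) and b) to arbitrary constant terms.

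Consider $\mathrm{GL}(n,D)$, with $D$ a central division algebra, or a metaplectic cover of $\mathrm{GL}(n)$. The orbits correspond to partitions of $n$, and the rank is the number of parts minus one. The datum is therefore a single Whittaker function, and automorphy amounts to the $[n/2]$ formulas indexed by the partitions $(n-m,m)$. For split $G_2$, the datum consists of a Whittaker function and the coefficients indexed by étale cubic algebras, and there are two formulas. For $\mathrm{Sp}(2n)$, an orbit is a partition with a quadratic form for each even part. Its rank is the sum of the Witt indices plus half the number of odd parts.

The point of the theorem is that orbits of rank at least two impose no condition. When $G$ has semisimple $k$-rank at least two, these include the zero orbit, whose coefficient is $\phi$ itself. Each direction $Y$ in the centralizer gives a candidate for $\phi_{h,f}$, and we prove that the candidate is locally constant in $Y$. In rank at least two the directions form a connected sphere. We also need estimates that are uniform over infinitely many rational orbits. These require an analogue for reductive groups of Cassels' bound [Ca] for the least zero of a quadratic form, which we deduce from [MST].

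The deformation of $h$ along a line comes from Gomez, Gourevitch and Sahi [GGS], who built on the root exchange of [GRS]. In [GGKPS] it is applied to a form already known to be automorphic, and the uniqueness assertion in Theorem 1.4 is due to those authors. Our bookkeeping resembles DeBacker's use of Moy–Prasad filtrations [De]. The new assertion is existence. The integrals (1.6) are not Euler products in general, and we do not translate them into statements about $L$-functions. Unlike [Po], we assume polynomial growth.

Section 2 introduces systems of Fourier coefficients and states the height bound, which is proved in Section 3. We construct the two sides of (1.5) in Section 4 and study their Mellin transforms in Section 5. Section 6 proves the converse theorem.

## 2. Fourier coefficients and nilpotent orbits

Let $\widetilde G$ be a topological central extension of $G(\mathbb A)$ by a finite group, with a splitting over $G(k)$. The adelic points of a unipotent $k$-subgroup lift uniquely to $\widetilde G$ [MW, Appendix I], compatibly with conjugation and with the splitting. Fix a compact open subgroup $K$ of the finite part of $\widetilde G$, and the usual norm $\|g\|$ coming from a faithful representation of $G$.

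Let $\mathcal C$ be the space of smooth right $K$-invariant functions $F$ on $\widetilde G$ for which there is an $r$ such that

$$|DF(g)|\ll_D\|g\|^r \tag{2.1}$$

for all $D$ in the archimedean enveloping algebra, acting on the right. The group $G(k)$ acts on $\mathfrak g$ by conjugation and on $\mathcal C$ by $\gamma F(g)=F(\gamma^{-1}g)$. We write $B$ for the Killing form and $\dim f$ for $\dim[\mathfrak g,f]$. The height of $X\in\mathfrak g$ is $H(X)=\prod_v\max_i(1,|X_i|_v)$, in a fixed basis. The letter $c$ denotes constants that may change from line to line.

A *grading* $S$ is a Lie algebra grading $\mathfrak g=\bigoplus_{\lambda\in\mathbb R}\mathfrak g^S_\lambda$ by $k$-subspaces. Equivalently, it is an element of $\mathfrak a=X_*(A)\otimes\mathbb R$ for some maximal split torus $A$ of the derived group. Commuting gradings lie in a common $\mathfrak a$ and can be added. Put $|S|^2=\sum\lambda^2\dim\mathfrak g^S_\lambda$. Let $L_S$ be the Levi subgroup preserving $S$, and

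$$U_S=\exp\mathfrak g^S_{>0},\qquad N_S=\exp\mathfrak g^S_{\ge2}. \tag{2.2}$$

A *pair* $(S,f)$ consists of a grading and an element $f\in\mathfrak g^S_{-2}$. It defines the character $\psi_f(\exp X)=\psi(B(f,X))$ of $N_S(\mathbb A)$. A triple $(e,h,f)$ is *adapted* to $S$ if its members have degrees $2,0,-2$. In that case $S=h+Z$, where $Z$ is a grading that centralizes the triple. The pair is *neutral* if $Z=0$.

**2.3 Lemma.** *If $f$ has degree $-2$ for several commuting gradings, some triple $(e,h,f)$ is adapted to all of them. Two triples containing $f$ and adapted to $S$ are conjugate under $\exp(\mathfrak g^f\cap\mathfrak g^h_{<0}\cap\mathfrak g^S_0)$.*

*Proof.* Take any triple $(e_0,h_0,f)$, and let $x$ be the component of $e_0$ of degree $2$ for all the gradings. Then $h=[x,f]$ satisfies $[h,f]=-2f$. By Morozov's lemma a unique $e$ completes $(h,f)$ to a triple, and uniqueness makes $e$ homogeneous of degree $2$.

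By Kostant's theorem, $\exp(\mathfrak g^f\cap\mathfrak g^h_{<0})$ acts simply transitively on the neutral elements of triples containing $f$ [CM, Chapter 3]. An element carrying one adapted triple to another is therefore fixed by the torus defining $S$. ∎

We write $S'\succ S$ if $S$ and $S'$ commute and, on each joint eigenspace, every strict inequality between the $S$-degree and one of $-2,0,2$ also holds for the $S'$-degree. Within any $\mathfrak a$ this relation is transitive, and $\{S':S'\succ S\}$ is a convex open neighborhood of $S$. For $S'\succ S$ put

$$V=V(S,S')=\mathfrak g^S_{-2}\cap\mathfrak g^{S'}_{>-2},\qquad \mathfrak u=\mathfrak g^S_0\cap\mathfrak g^{S'}_{>0}. \tag{2.4}$$

Then $\mathfrak g^{S'}_{-2}\subset\mathfrak g^S_{-2}$, $L_{S'}\subset L_S$, and $U_{S'}=U_S\exp\mathfrak u$. Moreover $N_{S'}$ is normal in $N_S$, and the quotient is a vector group dual to $V$.

**2.5 Lemma.** *Let $S'\succ S$, and let $(e,h,f)$ be adapted to both. There are polynomial maps $u:V\to\exp\mathfrak u$ and $w:V\to V\cap\mathfrak g^e$, equivariant for the torus defining $S'-S$, such that $u(0)=1$ and*

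$$f+v=u(v)\,(f+w(v)).$$

*If $w(v)\ne0$, then $\dim(f+v)>\dim f$. If $S=h+tY$ and $S'=h+t'Y$ with $0\le t<t'$, then $w=0$.*

*Proof.* The decomposition $\mathfrak g=[\mathfrak g,f]\oplus\mathfrak g^e$ gives $V=[\mathfrak u,f]\oplus(V\cap\mathfrak g^e)$. Treat the $(S'-S)$-degrees in increasing order. At each stage write the current component as $[X,f]+w$, with $X\in\mathfrak u\cap[\mathfrak g,e]$, and conjugate by $\exp(-X)$. This removes $[X,f]$ and otherwise changes only higher degrees. The procedure defines $u$ and $w$.

The slice $f+\mathfrak g^e$ is transversal to every orbit it meets. It contracts to $f$ under a one-parameter group that preserves geometric nilpotent orbits [Sl]. Thus the orbit of $f+w$, for $w\neq0$, meets the slice in positive dimension, and $\dim(f+w)>\dim f$.

In the last case, $V$ has positive $Y$-degrees and $\mathfrak g^e$ has nonnegative $h$-degrees. No nonzero vector in their intersection can have $S$-degree $-2$. ∎

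For an $N_S(k)$-invariant $F\in\mathcal C$, define

$$p_{S,f}F(g)=\int_{N_S(k)\backslash N_S(\mathbb A)}F(ng)\,\overline{\psi_f(n)}\,dn, \tag{2.6}$$

with total measure one. These operators preserve the bounds (2.1), uniformly in $f$.

Let $\mathcal E(S,f)$ be the space of $F\in\mathcal C$ that transform on the left by $\psi_f$ under $N_S(\mathbb A)$, and are invariant under $U_S(k)$ and under the stabilizer $L_S(k)_f$. If $S'\succ S$, abelian Fourier expansion gives

$$F=\sum_{v\in V(S,S')}p_{S,f+v}F\qquad(F\in\mathcal E(S',f)). \tag{2.7}$$

For fixed $S$, a family $F_f\in\mathcal C$ indexed by a subset of $\mathfrak g^S_{-2}$ is *moderate* if there is an $r$ such that

$$|DF_f(g)|\ll_D H(f)^r\|g\|^r\quad\text{for all }D. \tag{2.8}$$

**2.9 Lemma.** *Suppose $(F_f)$ is moderate and each $F_f$ transforms by $\psi_f$ under $N_S(\mathbb A)$. Then $\sum_f|DF_f(g)|\ll_D\|g\|^{r'}$, with $r'$ independent of $D$.*

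*Proof.* Given $g$, there is a positive integer $m\ll\|g\|^c$ such that $g^{-1}\exp(mX)g\in K$ for all $X$ in a fixed compact open subgroup of $\mathfrak g^S_2\otimes\mathbb A_{\rm fin}$. On a cover, one includes the degree of the cover as a factor of $m$. Hence $DF_f(g)=0$ unless $mf$ lies in a fixed lattice. For such $f$ we have $H(f)\ll(m(1+|f|))^c$, where $|f|$ is an archimedean norm.

Differentiating the transformation law $j$ times at the infinite places gives

$$|DF_f(g)|\ll_{D,j}H(f)^r\,\|g\|^{r+cj}\,(1+|f|)^{-j}.$$

Choose $j$ large, independently of $D$, and sum over $f$. ∎

A *datum* is a family indexed by the neutral pairs with $f$ distinguished, such that

$$W_{h,f}\in\mathcal E(h,f),\qquad W_{\gamma h,\gamma f}=\gamma W_{h,f}\quad(\gamma\in G(k)),\qquad (W_{h,f})_f\text{ is moderate for each }h. \tag{2.10}$$

We also allow prescribed *constant terms*. These are functions $\phi_P\in\mathcal C$, one for each proper parabolic $k$-subgroup $P$, invariant under the adelic points of its unipotent radical. We require that $\phi_{\gamma P\gamma^{-1}}=\gamma\phi_P$, and that $\phi_Q$ be the constant term of $\phi_P$ along $Q$ when $Q\subset P$. In the cuspidal case they all vanish.

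Let $P(S)$ be the smallest parabolic subgroup whose Lie algebra contains $\mathfrak g^S_{\ge-2}$. For dominant $S$, its Levi subgroup has the simple roots $\alpha$ with $\alpha(S)\le2$, so its nilradical lies in $\mathfrak g^S_{>2}$. Fix $R$, larger than $|h|$ for every triple, such that $P(S)\ne G$ when $|S|>R$. If $S'\succ S$ and $|S|>R$, then $P(S')\subset P(S)$ and

$$p_{S',f}\,\phi_{P(S')}=p_{S',f}\,\phi_{P(S)}=\sum_{v\in V(S,S')}p_{S,f+v}\,\phi_{P(S)}. \tag{2.11}$$

Given a datum and constant terms, a *system of level $d$* is a family $F_{S,f}\in\mathcal E(S,f)$, indexed by the pairs with $\dim f\ge d$, such that

$$
\begin{aligned}
&\text{a) } F_{\gamma S,\gamma f}=\gamma F_{S,f}\ \text{ for }\gamma\in G(k),\\
&\text{b) } F_{S',f}=\textstyle\sum_{v\in V(S,S')}F_{S,f+v}\ \text{ for }S'\succ S,\\
&\text{c) } F_{S,f}=p_{S,f}\,\phi_{P(S)}\ \text{ for }|S|>R,\\
&\text{d) } F_{h,f}=W_{h,f}\ \text{ for distinguished }f,\\
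&\text{e) } (F_{S,f})_f\ \text{ is moderate for each }S.
\end{aligned} \tag{2.12}
$$

The sum in b) makes sense by Lemmas 2.5 and 2.9. If $\phi\in\mathcal C$ is $G(k)$-invariant, the functions $p_{S,f}\phi$ form a system of level $0$ for its own datum and constant terms.

To construct systems we must preserve e). This is the purpose of the next statement, whose proof is the subject of Section 3.

**2.13 Proposition.** *For each $S\in\mathfrak a$ there is a finite set $\Xi\subset\mathfrak a$ with the following property. Every $f\in\mathfrak g^S_{-2}$ can be written as $\gamma f_0$, with $\gamma\in L_S(k)$ and $\|\gamma\|\ll H(f)^c$, in such a way that*

a) *$f_0$ belongs to a triple adapted to $S$ whose neutral element lies in $\Xi$;*

b) *if $(S,f)$ is neutral and $f$ is not distinguished, then $f_0$ has degree zero for some nonzero $Y\in\Xi$.*

## 3. Proof of Proposition 2.13

We begin with two lemmas. The first is elementary.

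**3.1 Lemma.** *Suppose $X\in\mathfrak g^S_0$, and $\operatorname{ad}X$ is diagonalizable with integer eigenvalues of bounded size. Then $X=\gamma X_0$, where $X_0$ lies in a fixed finite subset of $\mathfrak a$, $\gamma\in L_S(k)$, and $\|\gamma\|\ll H(X)^c$.*

*Proof.* Conjugacy of maximal split tori shows that $X$ is conjugate under $L_S(k)$ to one of finitely many $X_0\in\mathfrak a$. Let $U^\pm\subset L_S$ be the unipotent groups defined by $\pm X_0$. The map $(u,u')\mapsto uu'X_0$ is an open immersion of $U^-\times U^+$ into the geometric orbit of $X_0$. Since $L_S(k)$ is Zariski dense, finitely many rational translates of the image cover the orbit.

We can therefore take the entries of $\gamma$ from a finite list of rational functions of $X$, with denominators nonzero at $X$. Their heights are polynomially bounded. ∎

**3.2 Lemma.** *Let $\mathfrak s=\mathbb Q^n$ be a semisimple Lie algebra with integral structure constants of absolute value at most $H\ge2$. If $\mathfrak s$ contains a nonzero nilpotent element, it contains one of height at most $H^{c}$, where $c$ depends only on $n$.*

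*Proof.* Let $\mathbf S$ be the simply connected group with Lie algebra $\mathfrak s$, and $\iota:\mathbf S\to\mathrm{SL}_n$ its adjoint representation. Let $\Omega$ be the product of $\mathrm{SL}_n(\widehat{\mathbb Z})$ with a fixed small neighborhood of the identity in $\mathrm{SL}_n(\mathbb R)$. Normalize Haar measure on $\iota(\mathbf S(\mathbb A_{\mathbb Q}))$ so that its orbit in $\mathrm{SL}_n(\mathbb A_{\mathbb Q})/\mathrm{SL}_n(\mathbb Q)$ has mass one. Let $T$ be the larger of the height of the subspace $\operatorname{ad}\mathfrak s$ and the reciprocal of the measure of $\Omega\cap\iota(\mathbf S(\mathbb A_{\mathbb Q}))$.

By [MST, Theorem 1.5], for each $g\in\mathbf S(\mathbb R)$ there is a $\gamma\in\mathbf S(\mathbb Q)$ such that the adelic norm satisfies

$$\|\iota(g\gamma)\|\ll(T/\epsilon)^c. \tag{3.3}$$

Here $\epsilon$ is the length of the shortest nonzero vector of $\iota(g)\mathbb Z^n$, and the constants depend only on $n$.

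We claim that $T\le H^c$. For the height of $\operatorname{ad}\mathfrak s$ this is clear. For the measure, use the gauge form given by the basis of $\mathbb Z^n$, and the fact that $\mathbf S$ has Tamagawa number one [Ko], [Ch]. The discriminant $\Delta$ of the Killing form satisfies $|\Delta|\le H^c$.

If $p\nmid\Delta$ and $p$ is large in terms of $n$, then $\mathbb Z_p^n$ is the Lie algebra of a semisimple model of $\mathbf S$. The stabilizer of $\mathbb Z_p^n$ then has volume at least $p^{-n}|\mathbf S(\mathbb F_p)|\ge(1-p^{-2})^n$. At each remaining prime the volume is at least $p^{-c}$, because the image of the stabilizer contains a subgroup of bounded index in $\exp(p^2\operatorname{ad}\mathbb Z_p^n)$. At infinity, $\iota^{-1}(\Omega)$ contains the exponential of a ball of radius $\gg H^{-1}$. The product of these local sets maps to $\mathbf S(\mathbb A_{\mathbb Q})/\mathbf S(\mathbb Q)$ with fibers no larger than the center. Its image has measure at least $H^{-c}$, which proves the claim.

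By hypothesis, a split torus of $\mathbf S$ contracts some nonzero integral vector. By continuity we can choose $g$ so that $\epsilon$ is a small constant multiple of $H^{-1}$. Let $\iota(g)x$, with $x\in\mathbb Z^n$, have length $\epsilon$. The eigenvalues of $\operatorname{ad}x$ then have absolute value less than one. They are the roots of a monic integral polynomial, so they vanish. Thus $\iota(\gamma)^{-1}x=\iota(g\gamma)^{-1}\iota(g)x$ is nilpotent, and (3.3) bounds its height. ∎

We can now prove the proposition. Call an object *small* if its height is bounded by a fixed polynomial in $H(f)$.

The linear system $[[x,f],f]=-2f$ has a solution $x\in\mathfrak g^S_2$ by Lemma 2.3, and a small one by Cramer's rule. Then $h=[x,f]$ is the neutral element of an adapted triple. Lemma 3.1 gives a).

For b) we have $S=h$. By Lemma 3.1, it suffices to find a small nonzero $Y$ in $\mathfrak c=\mathfrak g^h_0\cap\mathfrak g^f$ that is diagonalizable with bounded integer eigenvalues. Linear algebra gives small bases of $\mathfrak c$, of its center, and of its derived algebra.

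If the derived algebra is isotropic, regard it as a Lie algebra over $\mathbb Q$, clear denominators, and apply Lemma 3.2. We obtain a small nonzero nilpotent element. As above, it has a small neutral element $Y\in\mathfrak c$.

Otherwise the central torus of the connected centralizer has a nonzero rational cocharacter. Over $\bar k$ this torus lies in one of finitely many conjugacy classes. The Galois group acts on its cocharacter lattice by isometries for $|\cdot|$, so only finitely many actions are possible. Hence there is a nonzero invariant cocharacter $Y$ of bounded length.

Choose a small $z$ in the center of $\mathfrak c$ on which the distinct weights of this torus in $\mathfrak g$ take distinct values. A bounded integral combination of the small basis will do. Lagrange interpolation expresses $\operatorname{ad}Y$ as a polynomial in $\operatorname{ad}z$. The values are bounded integers, and the nodes are algebraic numbers of bounded degree and polynomially bounded height. So $Y$ is small. ∎

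## 4. Voronoi summation for reductive groups

Throughout this section we are given a system of level $d+1$ and a nilpotent $f$ with $\dim f=d$.

An element $F\in\mathcal E(S,f)$ determines functions $F_{S,\gamma f}=\gamma F$ for all $\gamma\in L_S(k)$. Suppose $S'\succ S$ and $(S',f)$ is a pair. By Lemma 2.5, each $f+v$ with $v\in V(S,S')$ either equals $u(v)f$ or has larger orbit dimension. In the second case the given system supplies $F_{S,f+v}$. We may therefore set

$$\Sigma_{S,S'}F=\sum_{v\in V(S,S')}F_{S,f+v}. \tag{4.1}$$

Since $u$ is polynomial, the terms form a moderate family, and the sum lies in $\mathcal C$ by Lemma 2.9. Each term transforms by $\psi_f$ under $N_{S'}(\mathbb A)$ and is fixed by $U_S(k)$. The groups $\exp\mathfrak u$ and $L_{S'}(k)_f$ permute the terms. Thus $\Sigma_{S,S'}$ is an affine map from $\mathcal E(S,f)$ to $\mathcal E(S',f)$.

**4.2 Lemma.** a) *We have $p_{S,f}\Sigma_{S,S'}F=F$. In particular $\Sigma_{S,S'}$ is injective.*

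b) *If $S''\succ S'\succ S$ all commute, then $\Sigma_{S',S''}\Sigma_{S,S'}=\Sigma_{S,S''}$.*

c) *If $S=h+tY$ and $S'=h+t'Y\succ S$ with $0<t<t'$, then $\Sigma_{S,S'}$ is bijective. For $t=0$, its image contains each $F'\in\mathcal E(S',f)$ for which $p_{h,f}F'$ is invariant under $L_h(k)_f$.*

*Proof.* Part a) is orthogonality of characters.

For b), note that $V(S,S'')=V(S,S')\oplus V(S',S'')$. On the left, the term indexed by $v'\in V(S',S'')$ equals $\sum_{v\in V(S,S')}F_{S,f+v'+v}$. If $\dim(f+v')>d$, this is (2.12b). If $f+v'=\gamma f$ with $\gamma\in L_{S'}(k)$, it follows by applying $\gamma$ to (4.1), since $\gamma$ preserves $V(S,S')$.

For c), take $F'\in\mathcal E(S',f)$ and put $F=p_{S,f}F'$. It is invariant under $U_S(k)$. Suppose $t>0$. By Lemma 2.3, every element of $L_S(k)_f$ is a product $u_1\gamma_1$, where $\gamma_1$ fixes $h$, $f$ and $S$, and $\log u_1\in\mathfrak g^f\cap\mathfrak g^h_{<0}\cap\mathfrak g^S_0$. Then $\gamma_1\in L_{S'}(k)_f$. Also $\log u_1$ has positive $Y$-degrees, so $u_1\in U_{S'}(k)$. Both factors fix $F'$ and commute with $p_{S,f}$. Hence $F\in\mathcal E(S,f)$. When $t=0$ this holds by assumption.

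Finally, Lemma 2.5 gives $f+v=u(v)f$ for every $v$, so $p_{S,f+v}F'=u(v)F$. Now (2.7) says that $F'=\Sigma_{S,S'}F$. ∎

Fix a triple $(e,h,f)$ and a maximal split torus in its centralizer in the derived group. Let $\mathfrak z$ be the real cocharacter space of this torus; its dimension is the rank of $f$. A *solution* on an open subset of $\mathfrak z$, or of a line in $\mathfrak z$, is a family $F_Z\in\mathcal E(h+Z,f)$ such that, for each $Z$,

$$F_{Z'}=\Sigma_{h+Z,h+Z'}F_Z\quad\text{for all $Z'$ sufficiently near $Z$.}$$

By Lemma 4.2b, any element of $\mathcal E(h+Z,f)$ generates a solution on the convex open set $\operatorname{St}(Z)=\{Z':h+Z'\succ h+Z\}$. By Lemma 4.2a, the set on which two solutions agree is closed as well as open. A solution on a connected set is therefore determined by one of its values.

Each eigenspace of $Z\in\mathfrak z$ is a module for the triple, so $|h+Z|^2=|h|^2+|Z|^2$. Thus $\{Z:|h+Z|>R\}$ is the exterior of a ball. By (2.11), the functions $p_{h+Z,f}\,\phi_{P(h+Z)}$ form a solution there.

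**4.3 Proposition.** *This solution extends uniquely to $\mathfrak z-\{0\}$.*

*Proof.* Every component of a set $\{|Z|>\rho\}$ is unbounded, which gives uniqueness. Let $\rho$ be the infimum of the radii down to which the solution extends. It then extends to $\{|Z|>\rho\}$. Suppose that $\rho>0$.

For $|Z_0|=\rho$, choose a neighborhood of the form

$$\mathcal B=\{tZ:Z\in\omega,\ |t-1|<\epsilon\}\subset\operatorname{St}(Z_0),$$

with $\omega$ connected and open in the sphere. Take $t\in(1,1+\epsilon)$. By Lemma 4.2c, $F_{tZ_0}$ comes from an element of $\mathcal E(h+Z_0,f)$. That element generates a solution on $\mathcal B$, which agrees with the given one on the connected set $\mathcal B\cap\{|Z|>\rho\}$.

Two such local solutions agree on their overlap. Indeed, each point of the overlap is joined to $\{|Z|>\rho\}$ by a radial segment inside the overlap. Finitely many of the sets $\mathcal B$ cover the sphere, so the solution extends to a smaller radius. This is a contradiction. ∎

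The value $F_Z$ is determined by the restriction of the solution to the ray through $Z$. It is therefore independent of the choice of $\mathfrak z$, and can be computed as follows.

Let $Y\in\mathfrak z$ be nonzero. Call $t>0$ *critical* if some joint eigenspace of $h$ and $Y$, of nonzero $Y$-degree, has degree $0$ or $\pm2$ for $h+tY$. List the critical values as $t_1<\dots<t_m$, and put $t_0=0$, $t_{m+1}=\infty$, $S_j=h+t_jY$. The solution has a constant value $\Psi_j$ for $t_j<t<t_{j+1}$. The last value $\Psi_m$ is given by (2.12c), and vanishes in the cuspidal case. For $j=m,\dots,1$ we have

$$F_{S_j,\gamma f}=\gamma\,p_{S_j,f}\Psi_j\quad(\gamma\in L_{S_j}(k)),\qquad \Psi_{j-1}=\sum_{v\,\in\,\mathfrak g^{S_j}_{-2}\cap\,\mathfrak g^Y_{<0}}F_{S_j,f+v}. \tag{4.4}$$

Terms of larger orbit dimension are taken from the given system. We define

$$F^Y_{h,f}=p_{h,f}\Psi_0. \tag{4.5}$$

All these constructions commute with the action of $G(k)$.

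**4.6 Theorem.** *A system of level $d+1$ has at most one extension to level $d$. In any extension, $F_{h,f}=F^Y_{h,f}$ for all nonzero $Y\in\mathfrak z$. In particular, the coefficients of every $G(k)$-invariant $\phi\in\mathcal C$ satisfy* (1.5).

*Proof.* By (2.12a–c), the family $Z\mapsto F_{h+Z,f}$ in an extension is a solution on $\mathfrak z$ with the prescribed values near infinity. Proposition 4.3 determines it away from $0$. Lemma 4.2a then determines its value at $0$, unless $\mathfrak z=0$, in which case (2.12d) does. ∎

## 5. Zeta integrals

We keep the notation of Section 4 and assume that the constant terms vanish.

**5.1 Theorem.** *Let $f$ have rank one. The integrals* (1.6) *converge for $\operatorname{Re}s\gg0$. They have the properties in Theorem* 1.4c, *for all $g$, if and only if* (1.5) *holds.*

Call $F\in\mathcal C$ *rapid* if for every $j$ there is a $c_j$ such that $|F(a_tg)|\ll_j t^{-j}\|g\|^{c_j}$ for $t\ge1$. The theorem rests on the following estimate, which we prove afterwards.

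**5.2 Lemma.** *The function $F^Y_{h,f}$ and its right derivatives are rapid.*

*Proof of Theorem 5.1.* Apply the lemma to $Y$ and to $-Y$. Together with (2.1), it shows that both integrals converge in a right half plane and decay rapidly on vertical lines there.

If (1.5) holds, the common function and its derivatives decay rapidly along $a_tg$, both as $t\to\infty$ and as $t\to0$. This gives the continuation, the bounds and the functional equation.

Conversely, Mellin inversion expresses $F^Y_{h,f}(g)$ as the integral of $I_+(s,g)$ over a line far to the right. It expresses $F^{-Y}_{h,f}(g)$ as the integral of $I_-(-s,g)$ over a line far to the left. The integrands are the same entire function, and the Phragmén–Lindelöf principle allows us to move one line to the other. ∎

*Proof of Lemma 5.2.* Right derivatives commute with (4.4) and (4.5), so it suffices to show that these operations preserve rapidity. Let $\mu$ be the least positive degree of $Y$. Given $g$, choose $m\ll\|g\|^c$ as in Lemma 2.9, multiplying it by a fixed integer when necessary. The same $m$ serves for every $a_tg$.

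Consider the sum in (4.4). A nonzero term at $a_tg$ has $mv$ in a fixed lattice. Since $v$ has negative $Y$-degrees, $|a_t^{-1}v|\gg t^\mu|v|$. Differentiating the transformation law along $a_tX$, with $X\in\mathfrak g_2^{S_j}\otimes_{\mathbb Q}\mathbb R$, gives

$$|F_{S_j,f+v}(a_tg)|\ll_i H(f+v)^r\,\|a_tg\|^r\,\|g\|^{ci}\,(t^\mu|v|)^{-i}\qquad(v\ne0)$$

for every $i$. The sum over $v\ne0$ is therefore rapid.

It remains to show that $F=p_{S,f}\Psi$ is rapid when $\Psi=\Psi_j$ is, where $S=S_j$ and $j\geq0$. Put $V=\mathfrak g^S_{-2}\cap\mathfrak g^Y_{>0}$ and $V^*=\mathfrak g^S_2\cap\mathfrak g^Y_{<0}$. By (2.7) and Lemma 2.5, the Fourier expansion of $\Psi$ along $V^*$ is $\sum_{v\in V}u(v)F$. Fix a lattice $\Lambda\subset V$. For $v\in m\Lambda$, the finite part of $u(v)$ lies in $gKg^{-1}$. Hence

$$(u(v)F)(a_tg)=\beta(a_t^{-1}v),\qquad\text{where }\ \beta(x)=F(a_t\,u(x)^{-1}g)\quad(x\in V\otimes_{\mathbb Q}\mathbb R).$$

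On $|x|\le1$, the derivatives of $\beta$ of order $i$ are $O(t^{c_0}\|g\|^{c(i)})$, with $c_0$ independent of $i$.

Take $0<\eta<\mu/2$. Let $\omega$ be smooth and supported in the unit ball, with integral one and vanishing moments of orders $1,\dots,i-1$. Consider

$$J=\sum_{v\in m\Lambda}\omega(t^\eta a_t^{-1}v)\,\beta(a_t^{-1}v).$$

The lattice $t^\eta a_t^{-1}m\Lambda$ has covolume $\Delta\ll m^c$. Its dual is obtained from a fixed lattice by expanding all lengths by a factor $\gg t^{\mu-\eta}/m$. Poisson summation and Taylor's formula give

$$\Delta J=F(a_tg)+O\big(t^{c_0-\eta i}\|g\|^{c(i)}\big) \tag{5.3}$$

for all sufficiently large $i$.

On the other hand, Fourier inversion on $V^*(\mathbb A)$ gives

$$J=\iint\widehat\omega(X)\,\Psi\big(a_t\exp(t^\eta X+X')\,g\big)\,dX\,dX'.$$

Here $X$ is archimedean, and $X'$ runs over the annihilator of $m\Lambda$ in $V^*(\mathbb A_{\rm fin})$, with total measure one. Since $\Psi$ is rapid, for each $l$ we have $J\ll t^{-l+\eta c_l}\|g\|^{c_l}$, with $c_l$ independent of $\eta$ and $\omega$.

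Given $l$, choose $\eta$ so that $\eta c_l\le1$, and then choose $i$ so that $\eta i\ge c_0+l$. Now (5.3) gives $F(a_tg)\ll t^{1-l}\|g\|^c$. ∎

## 6. The converse theorem

**6.1 Theorem.** *Let $W$ be a datum and $(\phi_P)$ a family of constant terms. There is a $G(k)$-invariant $\phi\in\mathcal C$ with these distinguished coefficients and constant terms if and only if* (1.5) *holds for every $f$ of rank one, the conditions being read in order of decreasing $\dim f$. The function $\phi$ is unique.*

With Theorem 5.1, the case $\phi_P=0$ gives Theorem 1.4. Necessity and uniqueness follow from Theorem 4.6. We reduce existence to four lemmas. In the first three, we are given a system of level $d+1$, and (1.5) is assumed for all $f$ of rank one with $\dim f=d$.

**6.2 Lemma.** *If $\dim f=d$ and $f$ is not distinguished, the solution in Proposition* 4.3 *extends to all of $\mathfrak z$. Its value at $0$ is independent of the choice of $\mathfrak z$.*

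For a pair $(S,f)$ with $\dim f=d$, choose an adapted triple and write $S=h+Z$. Set $F_{S,f}=W_{h,f}$ if $f$ is distinguished, and $F_{S,f}=F_Z$ otherwise.

**6.3 Lemma.** *These functions are independent of the choices. Together with the given system, they satisfy* (2.12a–d).

**6.4 Lemma.** *They also satisfy* (2.12e).

**6.5 Lemma.** *In a system of level $0$, the function $\phi=F_{0,0}$ satisfies $p_{S,f}\phi=F_{S,f}$ for every pair.*

Granting these lemmas, start with the empty system of level $\dim\mathfrak g+1$. The first three lemmas extend it, one level at a time, to level $0$. The function $\phi=F_{0,0}$ is invariant under $L_0(k)=G(k)$, and by Lemma 6.5 its distinguished coefficients are the $W_{h,f}$.

For a proper parabolic subgroup $P$, choose $S$ with $L_SU_S=P$, with all positive degrees greater than $2$, and with $|S|>R$. The constant term of $\phi$ along $P$ is then $F_{S,0}$, which equals $\phi_P$ by (2.12c). This proves the theorem, subject to the lemmas.

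*Proof of Lemma 6.2.* Choose a ball about $0$ contained in $\operatorname{St}(0)$. Let $Z\ne0$ lie in the ball, and let $Z'$ be near $Z$. Since $N_{h+Z}\subset N_h$, Lemma 4.2a gives

$$p_{h,f}F_{Z'}=p_{h,f}\,p_{h+Z,f}F_{Z'}=p_{h,f}F_Z.$$

Thus $Y\mapsto F^Y_{h,f}$ is locally constant on $\mathfrak z-\{0\}$. If $\dim\mathfrak z\ge2$, it is constant by connectedness. If $\dim\mathfrak z=1$, it is constant by (1.5). Call its value $F$.

Let $C$ be the centralizer of the triple, so that $C(k)=L_h(k)_f$. The normalizer in $C(k)$ of our split torus permutes the directions $Y$, and therefore fixes $F$. For each $Y\neq0$, the group $C(k)\cap U_Y(k)$ lies in $U_{h+\epsilon Y}(k)$ and commutes with $p_{h,f}$, so it too fixes $F$. These subgroups generate $C(k)$, by conjugacy of maximal split tori under $C^\circ(k)$ and the Bruhat decomposition of $C^\circ(k)$. Hence $F\in\mathcal E(h,f)$.

Lemma 4.2c now gives $F_Z=\Sigma_{h,h+Z}F$ for small $Z$, so $F_0=F$ completes the solution. Any other choice of torus is conjugate to ours under $C(k)$ and gives the same $F$. ∎

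*Proof of Lemma 6.3.* We already know that the choice of $\mathfrak z$ does not matter, and that the construction commutes with $G(k)$. By Lemma 2.3, two adapted triples are conjugate under $L_S(k)_f$. This group fixes $F_Z\in\mathcal E(S,f)$. So $F_{S,f}$ is well defined and satisfies a). Properties c) and d) hold by construction.

For b), choose a triple adapted to both $S$ and $S'$. The commuting gradings $Z=S-h$ and $Z'=S'-h$ lie in a common $\mathfrak z$. On the connected set $\operatorname{St}(Z)$, our solution agrees with the one generated by $F_Z$. Thus $F_{Z'}=\Sigma_{S,S'}F_Z$, which by a) is the required identity. For distinguished $f$ we necessarily have $S'=S$, and there is nothing to prove. ∎

*Proof of Lemma 6.4.* First consider pairs $(S,f)$ with $\dim f=d$ and $S=h+Z$, $Z\ne0$. The critical values divide the ray $\{h+tZ:t\ge1\}$ into points and intervals. Let $\ell(S,f)$ be the number of these pieces. It is invariant under conjugation and bounded in terms of $G$.

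We prove by induction on $\ell$ that, for every $S$, the functions with $\ell(S,f)\le\ell$ form a moderate family. Write $f=\gamma f_0$ as in Proposition 2.13. Then $F_{S,f}=\gamma F_{S,f_0}$, and both $\|\gamma\|$ and $H(f_0)$ are polynomially bounded in $H(f)$. We may therefore suppose that $h$, and with it the ray, is independent of $f$.

If $\ell(S,f)=1$, the solution is constant on the ray, and (2.12c) gives the bound. Otherwise fix a point $S'$ in the next piece, so that $\ell(S',f)=\ell(S,f)-1$.

If $t=1$ is critical, then $F_{S,f}=p_{S,f}F_{S',f}$, and the induction hypothesis applies. If not, then $S\succ S'$ and

$$F_{S,f}=\sum_{v\in V(S',S)}F_{S',f+v}.$$

Each pair $(S',f+v)$ either has orbit dimension greater than $d$ or is conjugate to $(S',f)$. All the terms, for all the $f$ in question, thus belong to a single moderate family at $S'$. Lemma 2.9 bounds the sums uniformly in $f$. This completes the induction.

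Now consider neutral pairs $(h,f)$ with $h$ fixed. For distinguished $f$ the bound is part of (2.10). For the others, Proposition 2.13b reduces us to the case where $f$ is centralized by one of finitely many nonzero $Y$. Then $F_{h,f}=p_{h,f}F_{h+\epsilon Y,f}$, with $\epsilon$ independent of $f$, and the first part of the proof applies. ∎

*Proof of Lemma 6.5.* The differences $E_{S,f}=F_{S,f}-p_{S,f}\phi$ satisfy (2.12b). Fix $S$, and let $\mathcal T$ be the set of $t\ge0$ for which $E_{tS,f}=0$ for every $f$. It contains $0$, and it is open in $[0,\infty)$ by (2.12b).

Suppose $t>0$ and $[0,t)\subset\mathcal T$. For $t'<t$ close to $t$, we have $t'S\succ tS$ and $V(tS,t'S)=\mathfrak g^{tS}_{-2}$. Hence

$$0=E_{t'S,0}=\sum_{f\in\mathfrak g^{tS}_{-2}}E_{tS,f}.$$

Applying $p_{tS,f}$ shows that every term vanishes, so $t\in\mathcal T$. It follows that $\mathcal T=[0,\infty)$, and in particular $1\in\mathcal T$. ∎
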